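\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[mathscr]{eucal}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fH}{\mathfrak H}
\newcommand{\fW}{\mathfrak W}
\newcommand{\E}{\mathbb E}
\newcommand{\ve}{\varepsilon}
\newcommand{\oQ}{\overline Q}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
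\renewcommand{\qedsymbol}{$\blacksquare$}

\begin{document}

\title{A spectral criterion for W$^*$ and C$^*$-superrigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that $W^*$-superrigidity of a group can be certified by inspecting a single finite graph. Let $\G$ be given by a finite presentation with relators of length four. Assume that the link of the presentation is a regular graph of large degree and girth at least five, whose second eigenvalue is below an absolute constant. Then every isomorphism between $\cL(\G)$ and the von Neumann algebra of an arbitrary group comes from an isomorphism of groups, and the same holds for reduced $C^*$-algebras. It follows that groups given by suitable random presentations are $W^*$-superrigid with probability tending to one. All these groups are hyperbolic, linear, and have the Haagerup property.
\end{abstract}

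\maketitle

\section{Introduction}

\subsection{Background}

A countable group $\G$ is \emph{$W^*$-superrigid} if its von Neumann algebra $\cL(\G)$ determines it in the following strong sense. For every countable group $\La$, every $*$-isomorphism $\cL(\G)\to\cL(\La)$ has the form
\begin{equation}\label{grouplike}
u_g\mapsto \chi(g)\,w v_{\delta(g)}w^*,
\end{equation}
where $\delta:\G\to\La$ is a group isomorphism, $\chi$ is a character of $\G$, $w\in\cL(\La)$ is a unitary, and $u_g$, $v_k$ are the canonical unitaries. Many familiar groups are very far from this. The amenable groups with infinite conjugacy classes (icc) all have the same von Neumann algebra \cite{Co76}. By recent work, so do the nonabelian free groups, surface groups and limit groups \cite{OAI26b,Shl26,GW26}.

Ioana, Popa and Vaes \cite{IPV13} proved that $W^*$-superrigid groups exist. Their examples, and those of \cite{BV14}, are generalized wreath products. Amalgams followed in \cite{CI18}. Chifan, Diaz-Arias and Drimbe \cite{CDD20} added direct products, iterated amalgams and HNN extensions, and semidirect products with nonamenable core. Examples with property (T) were found in \cite{CIOS23}. Property (T) alone does not suffice, contrary to a conjecture of Connes \cite{OAI26a,Zh26}. On the positive side, there are recent rigidity theorems for property (T) lattices over local fields of characteristic zero \cite{OAI26c} and for mapping class groups \cite{CFS26}.

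Each of these results exploits a special feature of the group: a large abelian normal subgroup, large commuting subgroups, or an ambient algebraic group. A presentation written down at random is not expected to have any of these features. This leaves open whether superrigidity is exceptional or typical. For property (T), the corresponding question was answered by \.Zuk \cite{Zu03}, through a criterion that involves only the spectrum of a finite graph attached to a presentation. We prove a criterion of this kind for $W^*$-superrigidity.

\subsection{Statements of the main results}

Let $\langle S_0\mid R\rangle$ be a finite presentation whose relators are cyclically reduced words of length four, and put $S=S_0\sqcup S_0^{-1}$. Its \emph{link} is the graph on $S$ with one edge between $x^{-1}$ and $y$ for each occurrence of $xy$ as a cyclic subword of a relator.

\medskip\noindent{\bf Class $\mathscr S_\lambda$.} For $\lambda>0$, a group belongs to $\mathscr S_\lambda$ if it has such a presentation whose link
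\begin{enumerate}
\item is regular, of degree $D\geq 1/\lambda$;
\item has girth at least five, so in particular has no multiple edges;
\item has a normalized adjacency matrix whose second largest eigenvalue is at most $\lambda$.
\end{enumerate}

\begin{main}\label{A}
There is an absolute constant $\lambda_0>0$ such that every group in $\mathscr S_{\lambda_0}$ is $W^*$-superrigid.
\end{main}

No assumption is made on the other group $\La$. Neither (2) nor (3) can be omitted. The group $\mathbb F_m\times\mathbb F_m$, with $m$ large, violates only (2). The group $\G*\G$, with $\G\in\mathscr S_{\lambda_0}$, violates only (3). In both cases the von Neumann algebra has automorphisms that are not of the form \eqref{grouplike}.

The groups in $\mathscr S_{\lambda_0}$ are torsion free and hyperbolic, and they act geometrically on CAT(0) square complexes. Hence they have the Haagerup property \cite{NR97} and are linear over $\mathbb Z$ \cite{Ag13,HW08}. Their von Neumann algebras are strongly solid \cite{CS13}. In all these respects they resemble free groups.

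Sparse random graphs are expanders, so Theorem \ref{A} applies to random presentations. Both statements below concern groups with generators $x_j$, $j\in\mathbb Z/m$, as $m\to\infty$.

\begin{mcor}\label{B}
\begin{enumerate}
\item Choose $k$ positive words of length four independently and uniformly. Take as relators all their images under the powers of the shift $x_j\mapsto x_{j+1}$. If $k/\log m\to\infty$ and $k^4/m\to0$, then the group is $W^*$-superrigid with probability tending to one.
\item Fix a sufficiently large $k$. Choose independent uniform permutations $\alpha_i,\beta_i,\gamma_i$ of $\mathbb Z/m$, $1\le i\le k$, and take the $km$ relators $x_jx_{\alpha_i(j)}x_{\beta_i(j)}x_{\gamma_i(j)}$. The probability that the link has girth at least five stays bounded away from zero. Conditionally on this event, the group is $W^*$-superrigid with probability tending to one.
\end{enumerate}
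\end{mcor}

The second model is the square analogue of \.Zuk's permutation model, and the conditioning is a $C(4)$--$T(5)$ small cancellation condition. The criterion also gives explicit examples.

\begin{mcor}\label{C}
Let $K$ be a finite field of sufficiently large order $q\equiv1\pmod 4$. Let $i\in K$ satisfy $i^2=-1$ and put $\varphi(t)=(t,t^2)$. The group with generators $x_p$, $p\in K^2$, and relators
$$x_p\,x_{p+\varphi(t)}\,x_{p+\varphi(t)+\varphi(it)}\,x_{p+\varphi(t)+\varphi(it)+\varphi(-t)},$$
where $p\in K^2$ and $t$ runs over representatives of $K^\times/\langle i\rangle$, is $W^*$-superrigid.
\end{mcor}

Torsion free groups need not be determined by their reduced $C^*$-algebras \cite{CHS26}. Ours are, by the unique trace argument used in \cite{CI18,CDD20}.

\begin{mcor}\label{D}
Let $\G\in\mathscr S_{\lambda_0}$ and let $\La$ be any countable group. Every $*$-isomorphism $C^*_r(\G)\to C^*_r(\La)$ has the form \eqref{grouplike}, with $w\in\cL(\La)$.
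\end{mcor}

We do not compute $\lambda_0$. The criterion does not cover the usual density models of random groups, whose links contain short cycles.

We now describe the proof. As in \cite{IPV13}, we study the comultiplication $\Delta(v_k)=v_k\otimes v_k$ attached to an identification $\cL(\G)=\cL(\La)$. Two estimates are played against each other. By Garland's method \cite{Ga73}, a harmonic cocycle of $\G$ is almost constant along the walls of the Cayley complex; see \cite{BW23} for the cubical form of this method. By Kesten's bound, no nonzero cochain in a tempered representation is almost constant along walls.

Using these estimates, we attach to each generator $e$ a projection valued measure which records the wall that $\Delta(u_e)$ crosses. Noncommuting families of projections indexed by curves play a comparable role in \cite{CFS26}. The main work is to show that our measures almost commute. They then combine into a measure whose atoms have rank one, and this forces $\Delta(u_e)$ to be close to a multiple of $u_e\otimes u_e$ after a unitary conjugation. A last application of the two estimates removes the error.

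\subsection{Organization of the paper}
Section 2 sets up the operator algebraic tools. Section 3 contains the geometry, the two spectral estimates and the examples. Section 4 proves a compactness result, which is used in Section 5 to construct the measures. Their commutation is established in Section 6. Section 7 identifies $\Delta$ approximately, and Section 8 proves the results stated above.

\section{Preliminaries}

\subsection{Notations and terminology}\label{notation}
The symbol $\|\cdot\|$ always denotes a Hilbert space norm. For operators it is the tracial $L^2$-norm, while ``contraction'' refers to the operator norm $\|\cdot\|_\infty$. The letter $C$ denotes absolute constants. A unitary representation is \emph{tempered} if it is weakly contained in the regular representation.

A vector $\zeta$ in a Hilbert bimodule over a tracial von Neumann algebra $(\cN,\tau)$ has left and right \emph{densities} $l(\zeta),r(\zeta)\in L^1(\cN)_+$. They are defined by $\langle x\zeta,\zeta\rangle=\tau(l(\zeta)x)$ and $\langle\zeta x,\zeta\rangle=\tau(r(\zeta)x)$. We use the inequality of Araki and Yamagami \cite{AY81},
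\begin{equation}\label{AY}
\big\||A|-|B|\big\|\le\sqrt2\,\|A-B\|,
\end{equation}
in semifinite $L^2$-spaces. Viewing vectors as columns or rows over $\cN$, it shows that $\zeta\mapsto l(\zeta)^{1/2}$ and $\zeta\mapsto r(\zeta)^{1/2}$ are $\sqrt2$-Lipschitz.

The \emph{defect} of a bounded sequence $(\zeta^m)$ in a Hilbert space is the infimum of $\limsup_m{\rm dist}(\zeta^m,K)$ over all compact sets $K$.

We will prove Theorem \ref{A} by considering a sequence of groups $\G\in\mathscr S_\lambda$ with $\lambda\to0$, whose index is suppressed. The symbol $o(1)$ always refers to this sequence. Limits in any other parameter are taken with the group fixed. We write $A\approx B$ if $\E\|A-B\|^2=o(1)$, where $\E$ averages over the generators on which $A$ and $B$ depend.

Finally, we will conclude by means of the following result.

\begin{theorem}[{\cite[Theorem 3.1]{IPV13}}]\label{height}
Let $\G,\La$ be icc groups with $\cL(\G)=\cL(\La)$. If $\inf_{g\in\G}\max_{k\in\La}|\tau(u_gv_k^*)|>0$, then the identity map has the form \eqref{grouplike}.
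\end{theorem}

\subsection{Equivariant fields of operators}
Let $G$ be a torsion free icc group. Put $\cN=\cL(G)$ and $\cH=\ell^2G$, and let $\rho$ be the right regular representation. For a unitary representation $(\pi,V)$ of $G$, let $\cK_G(V)=\cH\otimes V$ be the $\cN$-bimodule given by
$$u_h(\delta_g\otimes v)u_k=\delta_{hgk}\otimes\pi(k^{-1})v .$$
We identify an operator $A:\cH\to\cH\otimes V$ that intertwines $\rho$ and $\rho\otimes\pi$ with the vector $A\delta_1$. The bimodule operations then become composition, and $r(A)=A^*A$. Composition also defines a product $AB\in\cK_G(V\otimes V')$ of $A\in\cK_G(V)$ and $B\in\cK_G(V')$, provided one of them has bounded densities. It satisfies
\begin{equation}\label{product}
\|AB\|^2=\tau\big(r(A)l(B)\big).
\end{equation}

A \emph{field} on a countable $G$-set $Z$ is an element of $\cK_G(\ell^2Z)$. We write it as a family of operators $A(z)$ on $\cH$, so that
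$$A(kz)=\rho_kA(z)\rho_k^*,\qquad\|A\|^2=\sum_{z\in Z}\|A(z)\delta_1\|^2 .$$
Taking adjoints preserves this norm. Fields can be restricted to invariant subsets of $Z$.

The commutant of $G$ on $\cH_Z=\cH\otimes\ell^2Z$ is a semifinite factor, with trace ${\rm Tr}(T)=\sum_z\langle T(\delta_1\otimes\delta_z),\delta_1\otimes\delta_z\rangle$. A field on $Z$ may be viewed as a column $\cH\to\cH_Z$ or as a diagonal operator on $\cH_Z$. A field on $Z\times Z'$ may be viewed as a matrix $\cH_{Z'}\to\cH_Z$. In each case its norm is the $L^2$-norm for this trace.

\subsection{Spectral measures}
A \emph{measure} on $Z$ is a field of positive operators with $\sum_zB(z)\le1$. It is \emph{spectral} if the $B(z)$ are projections with sum $1$. We put $B(Z_0)=\sum_{z\in Z_0}B(z)$, and we write $f_*B$ for the image of $B$ under an equivariant map $f$. A measure has norm and densities at most $1$. By \eqref{product}, multiplication by a spectral measure on either side is isometric. We use the following two facts repeatedly.
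\begin{enumerate}
\item[(M1)] Measures satisfy $\langle f_*B,f_*B'\rangle\ge\langle B,B'\rangle$. Hence $B\approx B'$ and $\|B\|\approx1$ imply $f_*B\approx f_*B'$.
\item[(M2)] If $P$ is spectral, then $\|PA-AP\|$ is $\sqrt2$ times the norm of $P(z)AP(z')$ on $\{z\ne z'\}$. When $PA\approx AP$ we say that $A$ and $P$ \emph{almost commute}. In that case $A$ almost commutes with every image of $P$.
\end{enumerate}
The next lemma is an equivariant form of the orthogonalization of positive operator valued measures; compare \cite{dlS21}.

\begin{lemma}\label{round}
Every measure $B$ on $Z$ with $\|B\|^2\ge1-\eta$ is within $C\sqrt\eta$ of a spectral measure. If $G$ acts freely on $Z$, then every spectral measure $P$ is supported on one orbit $Gz_0$, and there is a unitary $w\in\cN$ such that $P(kz_0)$ is the projection onto $\mathbb Cw\delta_{k^{-1}}$.
\end{lemma}

\begin{proof}
Spectral measures exist on every orbit, so we may assume that $\eta$ is small. Let $V$ be the column $(B(z)^{1/2})_z$, which is a contraction. The operator $VV^*$ has $L^2$-norm at most $1$ and diagonal $B$. Hence $\|VV^*-B\|^2\le\eta$ and $\|V\|^2\ge1-\eta$. So $V$ is within $\sqrt\eta$ of its polar part $V_0$, and $B$ is within $C\sqrt\eta$ of the projection $V_0V_0^*$. The same then holds for the diagonal projection $p=1_{(1/2,1]}(B)$, and $|{\rm Tr}(p)-1|\le C\eta$.

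Over an orbit with infinite stabilizers, the algebra of diagonal operators is diffuse. Over a free orbit, its projections have integer trace. We can therefore change $p$ by a diagonal projection of trace at most $C\eta$ so that ${\rm Tr}(p)=1$. By factoriality, the polar part of $pV_0$ extends to an isometry $V_1$ with range $p$, and $\|V_1-V\|\le C\sqrt\eta$. The spectral measure $z\mapsto V_1^*1_{\{z\}}V_1$ is as required.

In the free case, the ranks of $P(z)$ over a set of orbit representatives add up to $\|P\|^2=1$. The translates of a unit vector in the range of $P(z_0)$ form an orthonormal basis, so this vector is $w\delta_1$ for a unitary $w\in\cN$.
\end{proof}

If spectral measures $P$ and $P'$ almost commute, we apply the lemma to $P(z)P'(z')P(z)$. This gives a \emph{joint} spectral measure $R(z,z')\approx P(z)P'(z')$, whose marginals are $\approx P$ and $\approx P'$ by (M1). If $PP'\approx0$ outside an invariant subset, we may take $R$ to be supported on that subset.

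\subsection{Almost harmonic vectors}
Let $\sigma$ be a unitary representation of a group with a finite symmetric generating set $S$. Put $\mu=\E_{e\in S}\,\sigma(e)$ and $\|d\xi\|^2=\E_e\|\sigma(e)\xi-\xi\|^2=2\langle(1-\mu)\xi,\xi\rangle$.

\begin{lemma}\label{heat}
Let $0<\kappa<1$ and $\xi_j=(\frac{1+\mu}2)^j\xi_0$. There is a vector $\xi$ such that
$$\|\xi-\xi_0\|\le\kappa^{-2}\|d\xi_0\|,\qquad\|d\xi\|\le\|d\xi_0\|,\qquad\|\xi-\mu\xi\|\le\kappa\|d\xi\| .$$
Either $\xi=\xi_j$ for some $j$, or $\xi=\lim_j\xi_j$ is invariant.
\end{lemma}

\begin{proof}
We have $\|\xi_{j+1}-\xi_j\|\le\frac12\|d\xi_j\|$, and the spectral theorem gives $\|d\xi_{j+1}\|^2\le\|d\xi_j\|^2-\|\xi_j-\mu\xi_j\|^2$. Take the first $\xi_j$ that satisfies the third inequality, or the limit if there is none. Until that point, $\|d\xi_j\|^2$ is multiplied by at most $1-\kappa^2$ at each step. Summing the geometric series gives the first inequality.
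\end{proof}

\section{A class of groups with square presentations}

Let $\G\in\mathscr S_\lambda$ with $\lambda\le1/16$. Let $Y$ be its Cayley complex and put $n=|S|$. The girth condition gives $n>D^2$.

\subsection{Walls}
The complex $Y$ is a CAT(0) square complex. It is CAT($-1$) when the squares are given angles $2\pi/5$ \cite{BH99}. Thus $\G$ is torsion free, nonelementary hyperbolic and icc, and its nontrivial elements have cyclic centralizers. In particular, the conjugation representation on $\ell^2(\G\setminus\{1\})$ is tempered.

We recall standard facts about walls \cite{Sa95,HW08}. Let $\fW$ be the set of walls and $\fH$ the set of open half-spaces. The half-space $\fh$ has wall $\partial\fh$ and opposite $\fh^c$. Each wall $W$ is a $D$-regular tree. Its vertices are the edges of $Y$ dual to $W$, and its edges correspond to the squares it traverses. The union of these squares, called the carrier of $W$, is convex. Two crossing walls meet in exactly one square, and no three walls cross pairwise. The word length $|g|$ is the number of walls separating $1$ from $g$. Each $g$ has at most two \emph{first letters}, that is, letters $e\in S$ with $|e^{-1}g|<|g|$.

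\begin{lemma}\label{geometry}
\begin{enumerate}
\item At most one wall crosses two given distinct walls.
\item $\G$ acts freely on the finite sets of walls having at least two elements.
\item In a tempered representation, $\|\mu\|_\infty\le\sqrt{8/n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that $W_1\ne W_3$ both cross $W_2\ne W_4$. Then $W_1$ and $W_3$ are disjoint, and any wall separating them also crosses $W_2$ and $W_4$. So we may assume that no wall separates $W_1$ from $W_3$, and likewise for $W_2$ and $W_4$. The four carriers then meet pairwise, so they share a vertex by Helly's property. Its link contains a $4$-cycle, a contradiction.

(2) Since $\G$ is torsion free, it suffices to show that no $g\ne1$ stabilizes two distinct walls $W,W'$. Take vertices $x,x'$ in their carriers. The walls separating $x$ from $g^kx$ equal or cross $W$. All but $2d(x,x')$ of them also separate $x'$ from $g^kx'$, and so equal or cross $W'$. For large $k$ this contradicts (1).

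(3) Orient each edge of $Y$ towards $1$. The adjacency operator becomes $B+B^*$, where $B$ has row sums at most $2$ and column sums at most $n$. Hence $\|B\|_\infty\le\sqrt{2n}$.
\end{proof}

\subsection{Two spectral estimates}
A \emph{corner} is a pair $(e,a)$ of oriented edges that have the same origin and span a square. We then write $a\sim e$. We denote by $e^a$ the edge of that square which is parallel to $e$ and starts at the end of $a$, and by $\bar e$ the reverse of $e$. We identify $S$ with the set of edges starting at $1$. Unless stated otherwise, edges and corners are based at $1$ and chosen uniformly. Modulo $\G$, the corners $(e,a)$, $(a,e)$ and $(e^a,\bar a)$ have the same distribution. Condition (3) says that Hilbert space valued functions on $S$ satisfy
\begin{equation}\label{link}
\E_{e\sim a}\langle f_e,f_a\rangle\le\|\E f_e\|^2+\lambda\,\E\|f_e\|^2 .
\end{equation}

A \emph{cochain} in a unitary representation $\sigma$ of $\G$ is an equivariant function $\zeta$ on the oriented edges of $Y$. It is determined by its values on $S$, which are arbitrary. We put
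$$\|\zeta\|^2=\E\|\zeta_e\|^2,\qquad\|\nabla\zeta\|^2=\E_{e\sim a}\|\zeta_{e^a}-\zeta_e\|^2,\qquad(T\zeta)_e=\E_{a\sim e}\,\zeta_{e^a},$$
so that $\|\nabla\zeta\|^2=2\langle(1-T)\zeta,\zeta\rangle$. A \emph{cocycle} is a cochain $c$ with $c_{\bar e}=-c_e$ whose sum around each square is zero. It is \emph{harmonic} if $\E c_e=0$. Harmonic cocycles are orthogonal to the coboundaries $(d\xi)_e=\sigma(e)\xi-\xi$.

\begin{lemma}\label{garland}
Every cocycle satisfies $\|\nabla c\|^2\le4\|\E c_e\|^2+4\lambda\|c\|^2$.
\end{lemma}

\begin{proof}
We have $c_{e^a}-c_e=c_{a^e}-c_a$. Hence
$$\|c_{e^a}-c_e\|^2=\langle c_e,c_a\rangle-\langle c_e,c_{a^e}\rangle-\langle c_{e^a},c_a\rangle+\langle c_{e^a},c_{a^e}\rangle .$$
With its sign, each term is the inner product of the values of $c$ on the two edges leaving one vertex of the square. Now apply \eqref{link}.
\end{proof}

\begin{lemma}\label{kesten}
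In a tempered representation, $\|\zeta\|\le\|\nabla\zeta\|$ and $\|\zeta\|\le2\|\zeta-T\zeta\|$. Consequently, the component of any cochain $\zeta$ in a tempered subrepresentation has norm at most $\|\nabla\zeta\|$.
\end{lemma}

\begin{proof}
The operator $T$ is a matrix over $\mathbb C\G$. In the regular representation it is the simple random walk on a disjoint union of $D$-regular trees. So its norm is at most $2/\sqrt D\le1/2$.
\end{proof}

\subsection{Examples}

\begin{proposition}\label{examples}
Fix $\lambda>0$. Corollaries \ref{B} and \ref{C} hold with ``is $W^*$-superrigid'' replaced by ``belongs to $\mathscr S_\lambda$''.
\end{proposition}

\begin{proof}
In Corollary \ref{C}, the link joins $x_p^{-1}$ to $x_{p+\varphi(t)}$ for all $t\ne0$. It is simple and bipartite. It has no $4$-cycle, because $\varphi(t)+\varphi(t')$ determines $\{t,t'\}$. By the evaluation of Gauss sums, its second eigenvalue is at most $(\sqrt q+1)/(q-1)$.

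In Corollary \ref{B}, the link is a union of $4k$ perfect matchings between $S_0^{-1}$ and $S_0$. Label them by symbols $d_{ij}$, $i\le k$, $j\le4$. We view these symbols in the group $\mathbb Z^{3k}$ defined by the relations $\sum_jd_{ij}=0$. A cycle of length $2$ or $4$ gives an alternating sum of labels in which cyclically consecutive terms differ. Such a sum is nonzero in $\mathbb Z^{3k}$ and has bounded coordinates.

In the first model, the matchings are the translations by the images of the $d_{ij}$ under a uniformly random homomorphism $\mathbb Z^{3k}\to\mathbb Z/m$. So a short cycle exists with probability at most $Ck^4/m$. For fixed $j$, the $k$ translations are independent and uniform. By Hoeffding's inequality, applied to each nontrivial character of $\mathbb Z/m$, condition (3) fails with probability at most $Cm\exp(-\lambda^2k/4)$.

In the second model, a short cycle gives a fixed point of a nontrivial word of length at most $8$ in the $3k$ permutations. This is impossible if their Schreier graph has girth greater than $8$. The probability of that event has a positive limit, by the joint Poisson limit for the numbers of short cycles \cite{DJPP13}. For fixed $j$, the $k$ matchings are independent uniform permutations. The norm of their sum on the orthocomplement of the constants tends to $2\sqrt{k-1}$ in probability \cite{BC19}. So (3) holds with probability tending to one when $k\ge4/\lambda^2$.
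\end{proof}

\section{The comultiplication and a compactness technique}

From now on $\G\in\mathscr S_\lambda$, with $\lambda\to0$ as in Section \ref{notation}, and $\cM=\cL(\G)=\cL(\La)$. Let $\Delta(v_k)=v_k\otimes v_k$, and put
$$G=\G\times\G,\qquad\cN=\cM\bar\otimes\cM=\cL(G),\qquad\cK=\cK_G,\qquad\theta(g)=\Delta(u_g).$$
Every $\cN$-bimodule carries the representation $\sigma(g)\zeta=\theta(g)\zeta\theta(g)^*$ of $\G$, and cochains are taken with respect to it. Unless stated otherwise, an element $g=(g_1,g_2)$ of $G$ acts on $\G$-sets and representations of $\G$ through $g_1$. Thus $\cK(V)=\cK_\G(V)\otimes L^2(\cM)$. Since $\Delta$ is invariant under the flip, all our statements also hold for the second coordinate.

\begin{lemma}\label{tempered}
Let $V$ be a multiple of the regular representation of $\G$ and let $\cB$ be any $\cM$-bimodule. Then $\sigma$ is tempered on $\cK_\G(V)\otimes\cB$.
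\end{lemma}

\begin{proof}
The bimodule $\cK_\G(V)$ is a multiple of the coarse $\cM$-bimodule. So it is a multiple of the regular representation of $\La\times\La$. By Fell's absorption principle, the same is true of $\cK_\G(V)\otimes\cB$, where $\La\times\La$ acts through $\Delta$. Hence the latter is a multiple of the coarse $\Delta(\cM)$-bimodule, and $\sigma$ is a multiple of the regular representation.
\end{proof}

By Lemma \ref{geometry}(2), this applies to any field whose indices include two distinct walls.

We use a variant of the Gaussian deformation \cite{PS12} associated with the walls. Let $\Omega$ be the space of maps $\omega:\fH\to\{\pm1\}$ with $\omega(\fh^c)=-\omega(\fh)$, with independent uniform signs on different walls. Define representations of $\G$ on $L^2(\Omega)$ by
$$(\pi_t(x)v)(\omega)=\exp(itb_x(\omega))\,v(x^{-1}\omega),\qquad b_x(\omega)=\sum_{\fh\ni x,\ \fh\not\ni1}\omega(\fh).$$
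Then $\langle\pi_t(x)1,1\rangle=(\cos t)^{|x|}$. The representation $\pi_0$ splits according to the degree of polynomials in the signs. The degree one part embeds in $\ell^2\fH$. The part of degree at least two is a multiple of the regular representation, by Lemma \ref{geometry}(2).

The next lemma is a version of Popa's spectral gap argument \cite{Po08}. For $F\subset\G$, let $P_F$ be the projection of $\ell^2\G\otimes V\otimes\cB$ onto $\ell^2F\otimes V\otimes\cB$.

\begin{lemma}\label{tight}
Let $\zeta^m$ be a bounded sequence of cochains in bimodules $\cK_\G(V_m)\otimes\cB_m$. Assume that $\limsup_m\|\nabla\zeta^m\|\le\eta$, and that the cochains $l(\zeta^m)^{1/2}$ and $r(\zeta^m)^{1/2}$ in $L^2(\cN)$ have defect at most $\eta$. Then for every $\eta'>\eta$ there is a finite set $F\subset\G$ with $\limsup_m\|(1-P_F)\zeta^m\|\le C\eta'$.
\end{lemma}

\begin{proof}
For $K$ large we have $\limsup_m\|(l(\zeta^m)^{1/2}-K)_+\|<\eta'$, and likewise on the right. Multiply $\zeta^m_e$ on the left by $\min(1,Kl(\zeta_e^m)^{-1/2})$ and on the right by $\min(1,Kr(\zeta_e^m)^{-1/2})$. For large $m$, this moves $\zeta^m$ by at most $2\eta'$. We may therefore assume that all densities are at most $K^2$ and that $\limsup_m\|\nabla\zeta^m\|\le5\eta'$.

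For $0<t<1$, define an isometry $\alpha_t$ from $\cK_\G(V)\otimes\cB$ to $\cK_\G(V\otimes\pi_0)\otimes\cB$ by $\delta_x\otimes v\mapsto\delta_x\otimes v\otimes\exp(itb_{x^{-1}})$. It compresses the left and right actions of $y\in\cN$ to those of $\Phi_t(y)$, where $\Phi_t(u_g)=(\cos t)^{|g_1|}u_g$. We have $\|\Phi_t(\theta(e))-\theta(e)\|\to0$ as $t\to0$, and the densities are bounded. So we can fix $t$, independent of $m$, such that
$$\|\sigma(a)\alpha_t\zeta^m_e-\alpha_t\sigma(a)\zeta^m_e\|\le\eta'\quad\text{for all }a,e\in S.$$
The cochains $(\alpha_t\zeta^m_e)_{e\in S}$ then satisfy $\limsup_m\|\nabla\alpha_t\zeta^m\|\le6\eta'$. By Lemmas \ref{tempered} and \ref{kesten}, their components of degree at least two obey the same bound. On the other hand, the component of $\exp(itb_x)$ of degree at most one tends to $0$ as $|x|\to\infty$. So a large ball $F$ has the required property.
\end{proof}

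To verify the assumption on the densities, we use the group $\La$.

\begin{lemma}\label{tag}
A bounded sequence of cochains $\zeta^m$ in $L^2(\cN)$ has defect at most $C\limsup_m\|\nabla\zeta^m\|$.
\end{lemma}

\begin{proof}
Fix $\eta>\limsup_m\|\nabla\zeta^m\|$. Make $\cB=L^2(\cM)\otimes\ell^2\La$ into an $\cM$-bimodule by $v_a(v_q\otimes\delta_k)v_b=v_{aqb}\otimes\delta_{aka^{-1}}$. Define a $\Delta(\cM)$-bimodular isometry
$$\Upsilon:L^2(\cN)\to L^2(\cM)\otimes\cB,\qquad\Upsilon(v_p\otimes v_q)=v_p\otimes(v_q\otimes\delta_{pq^{-1}}).$$
For $a\ne b$, left or right multiplication by $v_a\otimes v_b$ carries the range of $\Upsilon$ into its orthocomplement. So the densities of $\Upsilon\zeta$ over $\cN$ are the densities of $\zeta$ over $\Delta(\cM)$.

The representation $\sigma$ is tempered on $L^2(\Delta(\cM))\ominus\mathbb C\cong\ell^2(\G\setminus\{1\})$. By \eqref{AY} and Lemma \ref{kesten}, the square roots of the densities of $\Upsilon\zeta^m$ are eventually within $\sqrt2\eta$ of the finite dimensional space of scalar cochains. Lemma \ref{tight} therefore gives a finite set $F\subset\G$ with
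$$\limsup_m\ \E\sum_{p,q\in\La}|\langle\zeta^m_e,v_p\otimes v_q\rangle|^2\,\|(1-P_F)v_p\|^2\le C\eta^2 .$$
Since $\|P_Fv_p\|\to0$ as $p\to\infty$, the part of $\zeta^m$ with $p$ outside a suitable finite set eventually has norm at most $C\eta$. By symmetry, the same holds for $q$.
\end{proof}

All the bimodules $\cK(\pi_t)$ have the same underlying Hilbert space $\cH\otimes L^2(\Omega)$. Their representations $\sigma_t$ converge strongly to $\sigma_0$ as $t\to0$.

\begin{proposition}\label{compact}
Let $t_m\to0$, and let $\zeta^m$ be cochains in $\cK(\pi_{t_m})$ that converge weakly to $\zeta$. Then $\limsup_m\|\zeta^m-\zeta\|\le C\limsup_m\|\nabla\zeta^m\|$.
\end{proposition}

\begin{proof}
Fix $\eta>\limsup_m\|\nabla\zeta^m\|$. By \eqref{AY} and Lemma \ref{tag}, we can apply Lemma \ref{tight} in each of the two coordinates. At the cost of an error $C\eta$, we may then assume that all $\zeta^m_e$ lie in $\ell^2F\otimes L^2(\Omega)$ for a finite set $F\subset G$.

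For any representation $(\pi,V)$, the quadratic form $\|\nabla\zeta\|^2$ on $(\ell^2F\otimes V)^S$ is $\langle\pi(A)\zeta,\zeta\rangle$, where $A$ is a fixed finite matrix over $\ell^1\G$. Indeed, the entries of $A$ are sums of products of two Fourier coefficients of the $\theta(e)$. Since $\|\pi_t(x)-\pi_0(x)\|_\infty\to0$, we may replace $\pi_{t_m}$ by $\pi_0$. Subtracting the weak limit does not increase the upper limit of the form. So we may also assume that $\zeta^m\to0$ weakly.

The component of degree zero now tends to $0$ in norm. The component of degree at least two is controlled by Lemma \ref{kesten}. For degree one, send $\delta_\fh\in\ell^2\fH$ to $\delta_\fh\otimes f_\fh$, where $f_\fh$ is the normalized indicator of the set of walls separating $1$ from $\partial\fh$. The size of this set tends to infinity with $\fh$. So, modulo compact operators, we obtain an equivariant isometry from $\ell^2\fH$ into a multiple of the regular representation. Compact operators are negligible on weakly null sequences. Hence Lemma \ref{kesten} controls this component too.
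\end{proof}

\section{A harmonic cocycle attached to the walls}

Let $\iota=\delta_1\otimes1\in\cK(\pi_t)$. As an operator, it is the isometry $\delta_g\mapsto\delta_g\otimes\exp(itb_{g_1^{-1}})$. Both its densities equal $1$, and
\begin{equation}\label{coefficient}
\langle y\iota y^*,\iota\rangle=\sum_{g\in G}(\cos t)^{|g_1|}|\langle y,u_g\rangle|^2\qquad\text{for }y\in\cN .
\end{equation}
Put $v^\sharp(\omega)=\overline{v(-\omega)}$. The antiunitary $J_t(\delta_g\otimes v)=\delta_{g^{-1}}\otimes\pi_t(g_1)v^\sharp$ fixes $\iota$ and satisfies $J_t(x\zeta y)=y^*(J_t\zeta)x^*$. So it commutes with $\sigma_t$ and exchanges the two densities. We write $z_t=-\log\cos t$.

\begin{lemma}\label{drift}
Let $\gamma_j$ be a product of $j$ independent uniform generators, and put
$$q_j(x)=\E\sum_{g:\,g_1=x}|\langle\theta(\gamma_j),u_g\rangle|^2,\qquad x\in\G .$$
\begin{enumerate}
\item We have $\|q_j\|\le(8/n)^{j/2}$. This remains true if $\theta$ is replaced by a unitary conjugate.
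\item For small $t>0$, every $\xi$ in the closed span of the vectors $\mu^j\iota\in\cK(\pi_t)$ satisfies $\|d\xi\|^2\ge2\big(1-(8/n)^{z_t/\log n}\big)\|\xi\|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
In $\cK(\ell^2\G)$ we have $q_j(x)=\langle\mu^j(\delta_1\otimes\delta_1),\delta_1\otimes\delta_x\rangle$. So (1) follows from Lemmas \ref{tempered} and \ref{geometry}(3).

Let $p>\log n/z_t\ge2$, with conjugate exponent $p'$. Then $x\mapsto(\cos t)^{|x|}$ belongs to $\ell^p\G$. Interpolating between $\ell^1$ and $\ell^2$ gives $\|q_j\|_{p'}\le(8/n)^{j/p}$. By \eqref{coefficient} and H\"older's inequality, $\langle\mu^j\iota,\iota\rangle=O((8/n)^{j/p})$ as $j\to\infty$. Hence $\mu$ has norm at most $(8/n)^{1/p}$ on the span in question, which gives (2).
\end{proof}

We now rescale almost invariant vectors to obtain a harmonic cocycle, in the spirit of \cite{Sh00}. Proposition \ref{compact} allows us to take the limit without passing to an ultraproduct.

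\begin{theorem}\label{harmonic}
There is a $G$-equivariant family of positive operators $F(\fh)$ on $\cH$, indexed by $\fh\in\fH$, with the following properties.
\begin{enumerate}
\item $F(\fh)+F(\fh^c)=1$. If each vertex lies in at most $k$ members of $\mathcal S\subset\fH$, then $\sum_{\fs\in\mathcal S}F(\fs)\le k$.
\item Put $F_y=\theta(y)F\theta(y)^*$. For an edge $e$ from $y$ to $y'$, put $X_e=F_{y'}-F_y$. Then $X$ is a harmonic cocycle in $\cK(\ell^2\fH)$, and $\|X\|^2\ge2-o(1)$.
\item There are $t_m\to0$ and $\xi^m\in\cK(\pi_{t_m})$ with $\|\xi^m-\iota\|\to0$ and $\lim_m\|d\xi^m\|^2/t_m^2\le\|X\|^2$.
\end{enumerate}
\end{theorem}

\begin{proof}
In $\cK(\pi_t)$ we have $\|d\iota\|\to0$ as $t\to0$. Apply Lemma \ref{heat} to $\iota$ with $\kappa=\|d\iota\|^{1/4}$, obtaining vectors $\xi^t\to\iota$. By Lemma \ref{drift}(2),
\begin{equation}\label{lower}
\liminf_{t\to0}\|d\xi^t\|^2/t^2\ge1-\log8/\log n .
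\end{equation}
In particular, $\xi^t$ is not invariant. So it is a finite convex combination $\sum_\gamma\nu_t(\gamma)\theta(\gamma)\iota\theta(\gamma)^*$, and hence a contraction fixed by $J_t$.

Put $c^t=d\xi^t/\|d\xi^t\|$. Pass to a sequence $t=t_m\to0$ along which $c^t\to c$ weakly and $t/\|d\xi^t\|\to\beta$. Then $c$ is a harmonic cocycle in $\cK(\pi_0)$, and $\beta\le1+o(1)$ by \eqref{lower}. Lemma \ref{garland} and Proposition \ref{compact} give $\|c\|\ge1-C\sqrt\lambda$.

\medskip\noindent{\bf Claim.} The cocycle $c$ is homogeneous of degree one in the signs.

\smallskip\noindent{\it Proof of the claim.} The component of degree at least two is a harmonic cocycle in a tempered representation. It vanishes by Lemmas \ref{garland} and \ref{kesten}. Let $h$ be the component of degree zero, which is a harmonic cocycle in $L^2(\cN)$. Since $J_t\to J_0$ strongly, we have $h_e=h_e^*$. The coboundary of $(\xi^t)^*\xi^t/\|d\xi^t\|\in\cN$ takes the value
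$$(\sigma_t(e)\xi^t)^*c^t_e+(c^t_e)^*\xi^t$$
on $e$. Both $\xi^t$ and $\sigma_t(e)\xi^t$ are contractions that converge to $\iota$ in $\|\cdot\|$. So this value converges weakly to $h_e+h_e^*=2h_e$. A harmonic cocycle that is a weak limit of coboundaries is zero. \hfill$\square$

\medskip
For $A\subset\G$, let $P_t(A)$ be multiplication by $g\mapsto1_A(g_1^{-1})(\cos t)^{|g_1|}$ on $\cH$. Put
$$F^t(A)=\sum_\gamma\nu_t(\gamma)\theta(\gamma)P_t(A)\theta(\gamma)^* .$$
After passing to a subsequence, each $F^t(\fh)$ converges weakly to an operator $F(\fh)$. This family is equivariant, since $\|\rho_kP_t(A)\rho_k^*-P_t(k_1A)\|_\infty\to0$. Also, $F^t(\G)=\int\xi^t\,d\omega$ converges strongly to $1$, since $\xi^t\to\iota$. This gives (1).

If $1\notin\fh$, then $\int\omega(\fh)\,\iota\,d\omega=i\tan(t)P_t(\fh)$ as operators on $\cH$. Taking convex combinations and passing to the limit, we get
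$$\int\omega(\fh)\,c_e\,d\omega=i\beta X_e(\fh)\delta_1 .$$
Since $c\neq0$ has degree one, $\beta>0$. It follows that $X$ is square summable and harmonic, and that $\beta^2\|X\|^2=2\|c\|^2$. This gives (2) and (3).
\end{proof}

\begin{proposition}\label{measures}
We have $\|X\|^2\approx2$. There is a cochain of spectral measures $Q_e$ on $\fH$ such that $Q_{\bar e}(\fh)=Q_e(\fh^c)$ and
\begin{enumerate}
\item $X_e(\fh)\approx Q_e(\fh)-Q_e(\fh^c)$ and $Q_{e^a}\approx Q_e$;
\item $F(\fh)Q_e(\fh)\approx0$;
\item $\E_{a\sim e}\,Q_a\approx0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $B_e(\fh)$ be the positive part of the selfadjoint contraction $X_e(\fh)$. Since $X_e(\fh^c)=-X_e(\fh)$, we have $B_e(\fh)B_e(\fh^c)=0$ and $\|B\|^2=\|X\|^2/2$. By Lemma \ref{garland}, $\|\nabla B\|\le o(1)\|B\|$.

Let $V_e$ denote $B_e$ viewed as a column. Let $H_e$ be the part of the matrix $|V_e^*|$ supported on the pairs $(\fh,\fk)$ with $\partial\fh=\partial\fk$. The remaining entries are indexed by two distinct walls. So \eqref{AY} and Lemmas \ref{tempered} and \ref{kesten} give
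$$\big\||V^*|-H\big\|\le o(1)\|B\| .$$
The conditional expectation that takes $|V_e^*|$ to $H_e$ takes $V_eV_e^*$ to the diagonal operator $B_e^2$. By the Kadison--Schwarz inequality, $H_e^2\le B_e^2$, and therefore $0\le H_e\le B_e\le1$. It follows that
$$\|(|V|-1)_+\|=\|(|V^*|-1)_+\|\le o(1)\|B\| .$$
But $\min(|V_e|,1)$ is a contraction in $\cN$, and $\|V\|=\|B\|\ge1-o(1)$. Hence $\|B\|\approx1$ and $|V_e|\approx1$.

Thus $V_e$ is close to its polar part $U_e$, and $|V_e^*|\approx U_eU_e^*$. Moreover, $\|B-H\|^2\le\|B\|^2-\|H\|^2=o(1)$. So the diagonal operator $B_e$ is close to a projection. The measure $U_e(\fh)^*U_e(\fh)$ is therefore $\approx B_e(\fh)^2\approx B_e(\fh)$, and Lemma \ref{round} gives spectral measures $Q_e\approx B_e$. Since $B_{\bar e}(\fh)=B_e(\fh^c)$, we can make this choice for one orientation of each orbit of edges and define $Q$ on the other by the stated formula. This proves (1).

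From $F\le1-X_e$ we get $\|F(\fh)Q_e(\fh)\|^2\le1-\langle X_e,Q_e\rangle\approx0$, which is (2).

By (1) and (2), $(1-F(\fh))X_e(\fh)\approx Q_e(\fh)$. As $X$ is harmonic, $\E Q_e\approx0$. Let $A$ be the normalized adjacency operator of the link. On functions of mean zero we have $0\le\lambda-A\le2$. Also $\langle AQ,Q\rangle\ge0$, since all the $Q_e(\fh)$ are positive. It follows that $(\lambda-A)Q\approx0$, which gives (3).
\end{proof}

The parameters $t_m$ in Theorem \ref{harmonic} depend on $\G$ and $\La$ in an uncontrolled way. We use interpolation to pass to a fixed parameter.

\begin{proposition}\label{vector}
For every $0<s<1$ there is $U\in\cK(\pi_s^{\oplus\infty})$ with both densities at most $1$, such that $\|U\|^2\ge1-s^2$ and $\|dU\|\le Cs$.
\end{proposition}

\begin{proof}
For a selfadjoint $h\in\cN$, put
$$M(h)=\sup\Big\{\tau\big(h(l(\zeta)+r(\zeta))\big)-\frac{\|d\zeta\|^2}{2z_s}\ :\ \zeta\in\cK(\pi_s),\ \|\zeta\|=1\Big\}.$$

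\noindent{\bf Claim.} $M(h)\ge2\tau(h)-3$.

\smallskip\noindent{\it Proof of the claim.} Fix $R>0$. Cut $[0,R]$ into intervals of lengths $R_0,\dots,R_k$ by a Poisson process of rate one, and let $a_1,\dots,a_k$ be independent uniform generators. For $z\in\mathbb C$, put
\begin{gather*}
A_z=\exp(zR_0h)\,\theta(a_1)\exp(zR_1h)\cdots\theta(a_k)\exp(zR_kh),\\
f(z)=\E\sum_{g\in G}\exp(-z|g_1|)\langle A_z,u_g\rangle\langle u_g,A_{\bar z}\rangle .
\end{gather*}
The function $f$ is bounded and continuous on $0\le{\rm Re}\,z\le z_s$, and holomorphic inside. On the imaginary axis the $A_z$ are unitaries, so $|f|\le1$.

For ${\rm Re}\,z=z_t$, define $L_z\zeta=\mu\zeta-\zeta+zh\zeta+\bar z\zeta h$ on $\cK(\pi_t)$. The Dyson expansion gives $\exp(RL_z)\iota=\E A_z\iota A_z^*$. So by \eqref{coefficient},
$$\E\sum_g\exp(-z_t|g_1|)\,|\langle A_z,u_g\rangle|^2=\langle\exp(RL_z)\iota,\iota\rangle .$$
When $t=s$, the real part of $L_z$ is at most $z_sM(h)$. By the Cauchy--Schwarz inequality, $|f|\le\exp(Rz_sM(h))$ on the line ${\rm Re}\,z=z_s$. For $t<s$ and $R=1/z_t$, the three lines theorem now gives
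$$\langle\exp(L_{z_t}/z_t)\iota,\iota\rangle=f(z_t)\le\exp M(h).$$
The operator $L_{z_t}/z_t$ is selfadjoint and bounded above by $2\|h\|_\infty$. So in the limit $t=t_m\to0$ we may replace $\iota$ by the vectors $\xi^m$ of Theorem \ref{harmonic}(3). By Jensen's inequality, $M(h)\ge2\tau(h)-\lim_m\|d\xi^m\|^2/(2z_{t_m})$. This limit is at most $\|X\|^2\le3$. \hfill$\square$

\medskip
Consider the pairs $(l(\zeta)+r(\zeta),x)$, where $\zeta$ is a unit vector in $\cK(\pi_s^{\oplus\infty})$ and $x\ge\|d\zeta\|^2/(2z_s)$. They form a convex subset of $L^1(\cN)_{\rm sa}\oplus\mathbb R$. By the claim and the Hahn--Banach theorem, its closure contains $(2,3)$.

Replacing $\zeta$ by $(\zeta\oplus J_s\zeta)/\sqrt2$, we obtain unit vectors with $\|d\zeta\|^2\le7z_s$ whose two densities are arbitrarily close to $1$ in $L^1(\cN)$. The vector $U=\min(1,l(\zeta)^{-1/2})\,\zeta\,\min(1,r(\zeta)^{-1/2})$ is then arbitrarily close to $\zeta$ and has densities at most $1$.
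\end{proof}

\section{Identification of the wall structure}

Let $\oQ_e$ be the image of $Q_e$ on $\fW$. We show that the measures $Q_e$ behave like the half-spaces adjacent to a single vertex of $Y$.

\begin{lemma}\label{commute}
Let $V_1,V_2$ be representations of $\G$, and let $\zeta$ be a cochain in $\cK_\G(V_1)\otimes\cK_\G(V_2)$ with densities at most $1$. Then $\E\|\oQ_e\zeta_e-\zeta_e\oQ_e\|^2\le C\|\nabla\zeta\|^2+o(1)$.
\end{lemma}

\begin{proof}
By \eqref{product}, the cochain $\zeta'_e=\oQ_e(W)\zeta_e\oQ_e(W')$ satisfies $\|\nabla\zeta'\|\le\|\nabla\zeta\|+o(1)$. Its restriction to $W\ne W'$ lies in a tempered representation. Apply Lemma \ref{kesten} and (M2).
\end{proof}

Call a pair of half-spaces $(\fh,\fk)$ \emph{remote} if $\fk=\fh^c$, or one of them contains the wall of the other, or a third wall separates their walls.

\begin{proposition}\label{remote}
Let $(e,b)$ be a random pair of generators with uniform marginals. Then $Q_e(\fh)Q_b(\fk)\approx0$ on the set of remote pairs.
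\end{proposition}

\begin{proof}
For a wall $W$, let $N_k(W)$ be the set of half-spaces $\fs$ such that $W\subset\fs^c$ and fewer than $k$ walls separate $W$ from $\partial\fs$.

\medskip\noindent{\bf Claim 1.} For fixed $k$, we have $F(\fs)Q_e(\fh)\approx0$ on $\{\fs\in N_k(\partial\fh)\}$.

\smallskip\noindent{\it Proof of Claim 1.} Suppose that two distinct members of $N_k(W)$ share a vertex and are separated from $W$ by equally many walls. They are not nested, so their walls cross. Hence each vertex lies in at most $2k$ members of $N_k(W)$, and $\sum_{\fs\in N_k(W)}F_y(\fs)^2\le2k$ for every $y$.

The cochain $\zeta_e(\fs,\fh)=F(\fs)Q_e(\fh)$, $\fs\in N_k(\partial\fh)$, therefore has finite norm. It lies in a tempered representation, and
$$(T\zeta-\zeta)_e(\fs,\fh)=\big(\E_{a\sim e}X_a(\fs)\big)Q_e(\fh)+\E_{a\sim e}\,F_a(\fs)\big(Q_{e^a}(\fh)-Q_e(\fh)\big).$$
This is $\approx0$ by Proposition \ref{measures}. Apply Lemma \ref{kesten}. \hfill$\square$

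\medskip\noindent{\bf Claim 2.} Fix $0<s<1$ and $k$ with $(\cos s)^k\le1/2$. On the pairs $(W,W')$ separated by at least $k$ walls, we have $\E\|\oQ_e(W)\oQ_b(W')\|^2\le Cs^2+o(1)$.

\smallskip\noindent{\it Proof of Claim 2.} For a wall $W$, put $\phi_W=\exp\big(is\sum\omega(\fs)\big)$, where the sum is over the half-spaces $\fs$ that contain $W$ but not $1$. Let $V_W\subset L^2(\Omega)^{\oplus\infty}$ consist of the vectors $\phi_Wv$, where $v$ depends only on the signs of $W$ and of the walls crossing $W$.

The subspace $\bigoplus_WV_W\otimes\delta_W$ of $\pi_s^{\oplus\infty}\otimes\ell^2\fW$ is invariant. Its orthocomplement is the direct sum of the spaces $V_W\omega_A\otimes\delta_W$, where $A$ is a nonempty finite set of walls disjoint from $W$ and $\omega_A$ is the product of their signs. The group $\G$ permutes these summands freely. So the orthocomplement is a multiple of the regular representation.

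Take $U$ from Proposition \ref{vector}. The cochains $\oQ_eU$ and $U\oQ_e$ have $\|\nabla\cdot\|\le Cs+o(1)$. By Lemmas \ref{tempered} and \ref{kesten}, they lie in the invariant subspace up to an error $Cs+o(1)$. Up to the same error, the field
$$\Psi(W,W')=\oQ_e(W)\,U\,\oQ_b(W')$$
therefore has its entries in $\cH\otimes V_W$, and also in $\cH\otimes V_{W'}$.

If $k$ walls separate $W$ from $W'$, then integrating over their signs gives $|\langle v,v'\rangle|\le(\cos s)^k\|v\|\|v'\|$ for $v\in V_W$ and $v'\in V_{W'}$. So $\Psi$ has norm at most $Cs+o(1)$ on these pairs. By Lemma \ref{commute}, the same holds for $U\oQ_e(W)\oQ_b(W')$. By \eqref{product}, removing $U$ increases the squared norm by at most $\tau(1-r(U))\le s^2$. \hfill$\square$

\medskip
For any half-space $\fs$ we can write
$$Q_e(\fh)Q_b(\fk)=\big(F(\fs)Q_e(\fh)\big)^*Q_b(\fk)+Q_e(\fh)\big(F(\fs^c)Q_b(\fk)\big).$$
We choose $\fs$ according to the type of the remote pair.
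\begin{itemize}
\item If between $1$ and $k$ walls separate $\partial\fh$ from $\partial\fk$, let $\fs$ be the side containing $\partial\fk$ of such a wall. Summed over all these triples, both terms are negligible by Claim 1.
\item If $\partial\fh\subset\fk$ and no wall separates, take $\fs=\fk^c$. The first term is negligible by Claim 1, and the second by Proposition \ref{measures}(2). The case $\partial\fk\subset\fh$ is symmetric.
\item If $\fk=\fh^c$, take $\fs=\fh$ and use Proposition \ref{measures}(2) twice.
\end{itemize}
Claim 2 covers the remaining pairs. Since $s$ is arbitrary, the proof is complete.
\end{proof}

\begin{lemma}\label{cross}
For a corner $(e,a)$, we have $\oQ_e(W)Q_a(\fk)\approx0$ on the pairs for which $\partial\fk$ does not cross $W$.
\end{lemma}

\begin{proof}
The pairs with $W\subset\fk$ are covered by Proposition \ref{remote}. The pairs with $W\subset\fk^c$ are covered by the same proposition at the corner $(e^a,\bar a)$. The pairs with $W=\partial\fk$ contribute $\E\langle\oQ_e,\oQ_a\rangle$, which is $o(1)$ by Proposition \ref{measures}(3).
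\end{proof}

Let $\Theta$ be the set of pairs $f=(W,\fk)$ such that $\partial\fk$ crosses $W$. Such a pair is an oriented edge of the tree $W$. Its origin $\mathsf o(f)\subset\fk^c$ and its terminus $\mathsf t(f)\subset\fk$ are edges of $Y$ dual to $W$. For an unoriented edge $\ve$ of $Y$ with dual wall $W_\ve$, put
$$K(\ve)=\{\fk:\mathsf o(W_\ve,\fk)=\ve\},\qquad K'(\ve)=\{\fk:\mathsf t(W_\ve,\fk)=\ve\}.$$

\begin{proposition}\label{gates}
For a corner $(e,a)$, the measures $\oQ_e$ and $Q_a$ almost commute. Let $R$ be their joint measure on $\Theta$. There are spectral measures $O_e$ on the set of edges of $Y$, depending only on $e$, such that $\mathsf o_*R\approx O_e$ and $\mathsf t_*R\approx O_{e^a}$.
\end{proposition}

\begin{proof}
Put $A_a(\ve)=Q_a(K(\ve))\oQ_e(W_\ve)$. This is a field of norm at most $1$. Let $A=\E_{a\sim e}A_a$.

\medskip\noindent{\bf Claim 1.} $A_a\approx A$ and $\|A\|\approx1$.

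\smallskip\noindent{\it Proof of Claim 1.} Let $a$ and $a'$ be independent neighbors of $e$. Let $\Phi_a:\cH_\fW\to\cH_\Theta$ have the entry $Q_a(\fk)\oQ_e(W)$ at $((W,\fk),W)$. Let $Z:\cH_\Theta\to\cH_\Theta$ have the entry $Q_{a'}(\fk')Q_a(\fk)$ at $((W,\fk'),(W,\fk))$. All other entries are zero. Both operators are contractions, and $\|\Phi_a\|\le1$. By Lemma \ref{cross}, $\langle Z\Phi_a,\Phi_{a'}\rangle\approx1$.

Write $Z=Z_0+Z_1+Z_2$, according to whether the two oriented edges of $W$ have the same origin, are opposite, or neither. Then $\langle Z_0\Phi_a,\Phi_{a'}\rangle=\langle A_a,A_{a'}\rangle$. In the other two cases the pair $(\fk',\fk)$ is remote. Thus $\|Z_1\Phi_a\|\le\|Q_{a'}(\fk^c)Q_a(\fk)\|\approx0$ by Proposition \ref{remote}. In $Z_2$, each pair $(\fk',\fk)$ occurs for at most one $W$, by Lemma \ref{geometry}(1). So $\|Z_2\|\approx0$ as well. Hence $\langle A_a,A_{a'}\rangle\approx1$, which proves the claim. \hfill$\square$

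\medskip\noindent{\bf Claim 2.} $A(\ve)\approx\oQ_e(W_\ve)A(\ve)$.

\smallskip\noindent{\it Proof of Claim 2.} Let $\Xi_a$ be the matrix with the entry $Q_a(\fk)\oQ_e(W_\ve)$ at $(\fk,\ve)$ when $\fk\in K(\ve)$, and zero otherwise. The diagonal of $\Xi_a\Xi_a^*$ is dominated by $Q_a$. By Lemma \ref{geometry}(1), each of its other entries consists of at most one term $Q_a(\fk)\oQ_e(W)Q_a(\fk')$. Hence the $L^4$-norm satisfies $\|\Xi_a\|_4^4\le2$.

Let $Z$ now be the contraction with entries $\oQ_e(W)Q_a(\fk)$, and let $Z^\times$ be its restriction to $\Theta$. The product $Z\Xi_a$ has entries $\oQ_e(W)A_a(\ve)$. Let $H$ be the restriction of $\E_{a\sim e}Z\Xi_a$ to $\{W\ne W_\ve\}$. We must show that $H\approx0$. Passing to the block diagonal part $\{W=W_\ve\}$ is contractive on $L^4$, so $\|H\|_4\le3$. We have
$$\|H\|^2=\E_{a\sim e}\langle Z^\times\Xi_a,H\rangle+\E_{a\sim e}\langle(Z-Z^\times)\Xi_a,H\rangle .$$
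By H\"older's inequality, the second term is at most $\E_{a\sim e}\|Z-Z^\times\|\,\|\Xi_a\|_4\|H\|_4$. This is negligible by Lemma \ref{cross}.

For $W\ne W_\ve$, at most one $\fk\in K(\ve)$ has a wall crossing $W$, and this $\fk$ does not depend on $a$. The corresponding entry of $Z^\times\Xi_a$ is $\oQ_e(W)Q_a(\fk)\oQ_e(W_\ve)$. So the first term is at most $\|\E_{a\sim e}Q_a\|$, which is negligible by Proposition \ref{measures}(3). \hfill$\square$

\medskip
By the two claims, the measures
$$B_a(\ve)=\oQ_e(W_\ve)Q_a(K(\ve))\oQ_e(W_\ve)$$
satisfy $B_a\approx A_a\approx A$. Apply Lemma \ref{round} to $\E_{a\sim e}B_a$ to obtain $O_e\approx B_a$.

The same claims at the corner $(e^a,\bar a)$, together with $\oQ_{e^a}\approx\oQ_e$, give
$$\big(1-\oQ_e(W)\big)Q_a(K'(\ve'))\oQ_e(W)\approx0,\qquad W=W_{\ve'} .$$
Multiply on the right by $B_a(\ve)$, for the edges $\ve$ dual to $W$, and then replace $B_a$ by $A_a$. These replacements are legitimate because, for fixed $W$, the projections $Q_a(K'(\ve'))$ are mutually orthogonal. If $(W,\fk)$ has origin $\ve$ and terminus $\ve'$, then $Q_a(K'(\ve'))A_a(\ve)=Q_a(\fk)\oQ_e(W)$. Thus
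$$\big(1-\oQ_e(W)\big)Q_a(\fk)\oQ_e(W)\approx0$$
on $\Theta$, and hence everywhere by Lemma \ref{cross}. This is the asserted commutation. Finally, (M1) gives $\mathsf o_*R\approx B_a\approx O_e$. The statement about $\mathsf t_*R$ is the same statement for the corner $(e^a,\bar a)$.
\end{proof}

\begin{proposition}\label{central}
Let $P_e$ be a cochain of spectral measures on a $\G$-set, on which $G$ acts through either coordinate. Assume that $P_{e^a}\approx P_e$. Then $P_e$ almost commutes with $\oQ_e$, and with $Q_a$ for a corner $(e,a)$.
\end{proposition}

\begin{proof}
The first assertion is Lemma \ref{commute}. For the second, let $R$ be as in Proposition \ref{gates}. By (M2), it suffices to show that $R(f)P_e(z)R(f')\approx0$ on $\{f\ne f'\}$. By the first assertion, we need only consider $f=(W,\fk)$ and $f'$ in the same tree $W$.

Write $W\cap\fk$ for the set of edges of $Y$ that are dual to $W$ and lie in $\fk$. The field
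$$H(\ve,\fk,z)=O_e(\ve)P_e(z)O_e(W_\ve\cap\fk),\qquad\fk\in K(\ve),$$
has norm at most $1$ and does not depend on $a$. Therefore
$$\E_{a\sim e}\|Q_a(\fk)H(\ve,\fk,z)\|^2=\big\langle(\E_{a\sim e}Q_a(\fk))H,H\big\rangle\le\|\E_{a\sim e}Q_a\|\approx0 .$$
We have $R(f)\approx Q_a(\fk)O_e(\mathsf o(f))$ and $O_e\approx\mathsf o_*R$. So the pairs with $\mathsf o(f')\subset\fk$ are negligible. The same argument at the corner $(e^a,\bar a)$, together with $P_{e^a}\approx P_e$, shows that the pairs with $\mathsf t(f')\subset\fk^c$ are negligible. The only oriented edge of $W$ going from $\fk^c$ to $\fk$ is $f$ itself.
\end{proof}

\section{Discretization of the comultiplication}

\begin{theorem}\label{discrete}
There are a unitary $w\in\cN$, maps $\alpha,\beta:S\to S$ and scalars $z_e\in\mathbb T$ such that $w^*\theta(e)w\approx z_e\,u_{\alpha(e)}\otimes u_{\beta(e)}$.
\end{theorem}

\begin{proof}
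Let $(e,a)$ be a corner. By Proposition \ref{central} and Lemma \ref{cross}, $Q_e$ and $Q_a$ have a joint measure $R'$ on the pairs $(\fh,\fk)$ whose walls cross. For such a pair, let $x(\fh,\fk)$ be the vertex of the square of crossing that lies outside both $\fh$ and $\fk$. Put $p_{e,a}=x_*R'$. Then $p_{e,a}\approx p_{a,e}$.

The vertex $x(\fh,\fk)$ is a function of $\fh$ and $\ve=\mathsf o(\partial\fh,\fk)$. The image of $R'$ on the pairs $(\fh,\ve)$ is the product of its marginals. By Proposition \ref{gates} it is $\approx Q_e(\fh)O_e(\ve)$, which does not involve $a$. So by (M1), $p_{e,a}\approx p_e:=\E_{a\sim e}\,p_{e,a}$, and hence $p_e\approx p_a$. By \eqref{link}, there is a single spectral measure $p$ on $\G$ with $p_{e,a}\approx p$.

Apply this to the corner $(\bar e,a^e)$ at the other end of $e$. It shows that $\sigma(e)p$ is close to the image of $R'$ under $(\fh,\fk)\mapsto x(\fh^c,\fk)$. In particular,
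\begin{equation}\label{adjacent}
p(x)\,(\sigma(e)p)(x')\approx0\quad\text{on the pairs of nonadjacent vertices.}
\end{equation}

Now carry out the whole construction in both coordinates of $G$, which we indicate by superscripts. By Proposition \ref{central}, each of $Q^1_e,Q^2_e,Q^1_a,Q^2_a$ almost commutes with each of $\oQ{}^1_e,\oQ{}^2_e,\oQ{}^1_a,\oQ{}^2_a$. The last four measures therefore have a joint spectral measure on the set of pairs of squares of $Y$. The group $G$ acts freely on this set. By Lemma \ref{round}, the joint measure consists of the rank one projections onto an orthonormal basis of $\cH$.

The measures $p^1,p^2,\sigma(e)p^1,\sigma(e)p^2$ almost commute with this joint measure. By (M2), they are close to measures that are diagonal in this basis. So they almost commute with one another.

Let $P$ be the joint measure of $p^1$ and $p^2$ on $G$. By Lemma \ref{round}, there is a unitary $w\in\cN$ such that $P(k)$ is the projection onto $\mathbb Cw\delta_{k^{-1}}$. Write $w^*\theta(e)w=\sum_gc_{e,g}u_g$. Then
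$$2\Big(1-\sum_g|c_{e,g}|^4\Big)=\|P\cdot\sigma(e)P-\sigma(e)P\cdot P\|^2\approx0 .$$
So $\max_g|c_{e,g}|\approx1$. By \eqref{adjacent}, $\sum_{g\notin S\times S}|c_{e,g}|^2\approx0$. The theorem follows.
\end{proof}

Call a map $a:S\to S$ \emph{diffuse} if $|a^{-1}(B)|/n=o(1)$ whenever $|B|/n=o(1)$. Compositions of diffuse maps are diffuse. Lemma \ref{drift}(1), with $j=1$, gives $\E\sum_{g_1\in B}|c_{e,g}|^2\le(8|B|/n)^{1/2}$. So $\alpha$ is diffuse, and by symmetry so is $\beta$. We say that a statement holds for \emph{most} $e$ if it fails with probability $o(1)$.

\begin{lemma}\label{powers}
Let $a,b:S\to S$, with $a$ diffuse. Assume that a unit vector $f\in\ell^2\G$ satisfies $u_{a(e)}fu_{b(e)}^*\approx f$. Then $a(e)=b(e)$ for most $e$.
\end{lemma}

\begin{proof}
Choose $g$ with law $|f|^2$, independently of $e$, and abbreviate $a=a(e)$, $b=b(e)$. The laws of $(agb^{-1},e)$ and $(g,e)$ differ by $o(1)$ in total variation. An element has at most two first letters, and $D/n=o(1)$. So with probability $1-o(1)$:
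\begin{itemize}
\item $a$ is not a first letter of $agb^{-1}$;
\item $a^{-1}$ is neither a first letter of $g$ nor adjacent to one in the link.
\end{itemize}
Let $W$ be the wall dual to the edge from $1$ to $a^{-1}$. By the first condition, $W$ separates $1$ from $gb^{-1}$. By the second, it does not separate $1$ from $g$. So $W$ is dual to the edge from $g$ to $gb^{-1}$. If $g\ne1$, a geodesic from $1$ to $g$ runs along the carrier of $W$, and its first letter is adjacent to $a^{-1}$. This was excluded. Hence $g=1$, and then $a=b$.
\end{proof}

\begin{theorem}\label{approx}
In Theorem \ref{discrete}, $\alpha(e)=\beta(e)=e$ for most $e$. Thus $w^*\theta(e)w\approx z_e\,u_e\otimes u_e$.
\end{theorem}

\begin{proof}
Since $\Delta$ is invariant under the flip, there is a unitary $y\in\cN$ with
$$(u_{\beta(e)}\otimes u_{\alpha(e)})\,y\approx y\,(u_{\alpha(e)}\otimes u_{\beta(e)}).$$
Write $y=\sum_xu_x\otimes y_x$, and apply Lemma \ref{powers} to $f(x)=\|y_x\|$. We get $\alpha(e)=\beta(e)$ for most $e$.

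As $\alpha$ and $\beta$ are diffuse, the conclusion of Theorem \ref{discrete} remains valid when $e$ is replaced by $\alpha(e)$ or by $\beta(e)$. Use it twice on each side of the identity $(\Delta\otimes{\rm id})\Delta(u_e)=({\rm id}\otimes\Delta)\Delta(u_e)$. Up to scalars and conjugation by fixed unitaries, the two sides are close to elementary tensors of group elements. Their first factors are $u_{\alpha(\alpha(e))}$ and $u_{\alpha(e)}$. As before, Lemma \ref{powers} gives $\alpha(\alpha(e))=\alpha(e)$ for most $e$.

So for most $e$, the generator $e'=\alpha(e)$ satisfies $\alpha(e')=\beta(e')=\alpha(e)=\beta(e)$. Then $\theta(e')$ is close to a scalar multiple of $\theta(e)$. These unitaries are orthogonal unless $e'=e$.
\end{proof}

\section{Superrigidity results for groups in class $\mathscr S_{\lambda_0}$}

It remains to turn the approximate identity of Theorem \ref{approx} into an exact one. Put $\theta_0(g)=u_g\otimes u_g$.

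\begin{theorem}\label{local}
Let $\theta':\G\to\mathscr U(\cN)$ be a homomorphism with $\theta'(e)\approx z_e\theta_0(e)$ for some scalars $z_e\in\mathbb T$. Then, far enough along the sequence of groups, there are a character $\chi$ of $\G$ and a unitary $y\in\cN$ such that $\theta'(g)=\chi(g)\,y\theta_0(g)y^*$ for all $g\in\G$.
\end{theorem}

\begin{proof}
Let $\cP=\cN\bar\otimes\overline\cN$, $\pi=\theta'\otimes\overline{\theta'}$ and $\pi'=\theta_0\otimes\overline{\theta_0}$. In this proof, $\sigma$ denotes the representation $\sigma(g)\zeta=\pi(g)\zeta\pi'(g)^*$ on $L^2(\cP)$. The scalars $z_e$ cancel, so $\|d1\|=o(1)$.

Identify $L^2(\cP)$ with the Hilbert--Schmidt operators on $L^2(\cN)$. Then $1$ is a rank one projection, and $\sigma$ is conjugation by the representation $x\mapsto\theta'(g)x\theta_0(g)^*$. Lemma \ref{heat} gives $\xi\approx1$ such that $c=d\xi$ satisfies $\|c\|=o(1)$ and $\|\E c_e\|\le o(1)\|c\|$. The vector $\xi$ lies in the closed convex hull of the orbit of $1$. So it is a contraction in $\cP$, and it is positive as an operator on $L^2(\cN)$.

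We show that $c=0$. Write $\doteq$ for equality up to an error $o(1)\|c\|$ in mean square. By Lemma \ref{garland}, $c_{e^a}\doteq c_e$. The representation ${\rm Ad}\,\pi'$ is tempered on $L^2(\cP)\ominus\mathbb C$, since nontrivial elements of $\G$ have cyclic centralizers. So \eqref{AY} and Lemma \ref{kesten} give $|c_e|\doteq\tau(|c_e|)$. The same holds for $|c_e^*|$, which has the same distribution.

It follows that $(1-\xi\xi^*)c_e\doteq0$. Using $\|c_a\|_\infty\le2$ and \eqref{link}, it also follows that
$$\E_{e\sim a}\|c_a^*c_e\|^2\le2\,\E_{e\sim a}\|c_a\|^2\|c_e\|^2+o(1)\|c\|^2\le\big(2\|c\|^2+8\lambda+o(1)\big)\|c\|^2 .$$
Consider the cochain $h_e=\xi^*c_e$ for ${\rm Ad}\,\pi'$. It satisfies
$$h_{e^a}-h_e=c_a^*c_{e^a}+\xi^*(c_{e^a}-c_e)\doteq0 .$$
By Lemma \ref{kesten} again, $h_e\doteq\tau(h_e)$. Since $c_e\doteq\xi h_e$, we obtain $\|c\|^2\le(1+o(1))\,\E|\tau(h_e)|^2$.

On the other hand, $\langle\sigma(e)\xi,\xi\rangle\ge0$ by positivity. So $\tau(h_e)=-\frac12\|c_e\|^2$ and $\|c_e\|^2\le2$. This gives $\E|\tau(h_e)|^2\le\frac12\|c\|^2$. Hence $c=0$.

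Thus the positive operator $\xi$ commutes with the representation $x\mapsto\theta'(g)x\theta_0(g)^*$. It is close to a rank one projection, so its largest eigenvalue is simple. A corresponding eigenvector $y$ satisfies $\theta'(g)y=\chi(g)y\theta_0(g)$ for a character $\chi$. Then $|y|$ commutes with $\theta_0(\G)$, and is a scalar because $\G$ is icc. So $y$ can be taken to be unitary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Suppose that no such $\lambda_0$ exists. Then there is a sequence of groups $\G\in\mathscr S_\lambda$ with $\lambda\to0$, and of identifications $\cL(\G)=\cL(\La)$, none of which has the form \eqref{grouplike}. Each $\La$ is icc, since $\cL(\La)$ is a factor. By Theorems \ref{approx} and \ref{local}, some member of the sequence satisfies
$$\Delta(u_g)\,y=\chi(g)\,y\,(u_g\otimes u_g)\quad\text{for all }g\in\G,$$
with a unitary $y\in\cN$.

Write $u_g=\sum_kb_kv_k$ and put $h(g)=\max_k|b_k|$. For $p,q,p',q'\in\La$, the Cauchy--Schwarz inequality gives
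$$\big|\langle\Delta(u_g)(v_p\otimes v_q),(v_{p'}\otimes v_{q'})(u_g\otimes u_g)\rangle\big|\le\sum_k|b_k\,b_{p'^{-1}kp}\,b_{q'^{-1}kq}|\le h(g).$$
Suppose that $h(g_m)\to0$. Approximating $y$ in $L^2(\cN)$ by finite sums, we get $\langle\Delta(u_{g_m})y,y(u_{g_m}\otimes u_{g_m})\rangle\to0$. But these numbers have modulus one. Hence $\inf_gh(g)>0$, and Theorem \ref{height} gives a contradiction.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{B}, \ref{C} and \ref{D}]
The first two follow from Theorem \ref{A} and Proposition \ref{examples}. For the third, $\G$ has trivial amenable radical, so $C^*_r(\G)$ has a unique tracial state \cite{BKKO17}. A $*$-isomorphism $C^*_r(\G)\to C^*_r(\La)$ therefore preserves the canonical traces. It extends to the von Neumann algebras, and Theorem \ref{A} applies.
\end{proof}

\begin{thebibliography}{BKKO17}

\bibitem[Ag13]{Ag13} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013).

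\bibitem[AY81]{AY81} H. Araki and S. Yamagami, \emph{An inequality for Hilbert--Schmidt norm}, Comm. Math. Phys. 81 (1981).

\bibitem[BW23]{BW23} E. Babson and V. Welker, \emph{Homological algebra and poset versions of the Garland method}, arXiv:2308.00972.

\bibitem[BV14]{BV14} M. Berbec and S. Vaes, \emph{W$^*$-superrigidity for group von Neumann algebras of left-right wreath products}, Proc. Lond. Math. Soc. 108 (2014).

\bibitem[BC19]{BC19} C. Bordenave and B. Collins, \emph{Eigenvalues of random lifts and polynomials of random permutation matrices}, Ann. of Math. 190 (2019).

\bibitem[BKKO17]{BKKO17} E. Breuillard, M. Kalantar, M. Kennedy and N. Ozawa, \emph{C$^*$-simplicity and the unique trace property for discrete groups}, Publ. Math. IH\'ES 126 (2017).

\bibitem[BH99]{BH99} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[CDD20]{CDD20} I. Chifan, A. Diaz-Arias and D. Drimbe, \emph{New examples of W$^*$ and C$^*$-superrigid groups}, arXiv:2010.01223.

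\bibitem[CFS26]{CFS26} I. Chifan, Z. Flood and Y. Suzuki, \emph{W$^*$-superrigidity of mapping class groups of closed surfaces and central quotients of braid groups}, arXiv:2612.44444.

\bibitem[CI18]{CI18} I. Chifan and A. Ioana, \emph{Amalgamated free product rigidity for group von Neumann algebras}, Adv. Math. 329 (2018).

\bibitem[CIOS23]{CIOS23} I. Chifan, A. Ioana, D. Osin and B. Sun, \emph{Wreath-like products of groups and their von Neumann algebras I: W$^*$-superrigidity}, Ann. of Math. 198 (2023).

\bibitem[CS13]{CS13} I. Chifan and T. Sinclair, \emph{On the structural theory of II$_1$ factors of negatively curved groups}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013).

\bibitem[Co76]{Co76} A. Connes, \emph{Classification of injective factors}, Ann. of Math. 104 (1976).

\bibitem[CHS26]{CHS26} J. Curda, S. Hua and R. Slutsky, \emph{C$^*$-algebras constructed using acyclic groups}, arXiv:2611.21817.

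\bibitem[dlS21]{dlS21} M. de la Salle, \emph{Orthogonalization of positive operator valued measures}, arXiv:2103.14126.

\bibitem[DJPP13]{DJPP13} I. Dumitriu, T. Johnson, S. Pal and E. Paquette, \emph{Functional limit theorems for random regular graphs}, Probab. Theory Related Fields 156 (2013).

\bibitem[Ga73]{Ga73} H. Garland, \emph{$p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups}, Ann. of Math. 97 (1973).

\bibitem[GW26]{GW26} \L. Grabowski and M. Wirth, \emph{Von Neumann algebras of limit groups and free complementation}, arXiv:2612.29318.

\bibitem[HW08]{HW08} F. Haglund and D. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008).

\bibitem[IPV13]{IPV13} A. Ioana, S. Popa and S. Vaes, \emph{A class of superrigid group von Neumann algebras}, Ann. of Math. 178 (2013).

\bibitem[NR97]{NR97} G. Niblo and L. Reeves, \emph{Groups acting on CAT(0) cube complexes}, Geom. Topol. 1 (1997).

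\bibitem[OAI26a]{OAI26a} OpenAI, \emph{A counterexample to Connes's rigidity conjecture}, Chapter 4 of \emph{Ten advances in mathematics and theoretical computer science}, 2026.

\bibitem[OAI26b]{OAI26b} OpenAI, \emph{An isomorphism of the free group factors}, preprint, 2026, github.com/openai/math.

\bibitem[OAI26c]{OAI26c} OpenAI, \emph{Arithmeticity of twisted finite correspondences for lattices over local fields}, preprint, 2026, github.com/openai/math.

\bibitem[PS12]{PS12} J. Peterson and T. Sinclair, \emph{On cocycle superrigidity for Gaussian actions}, Ergodic Theory Dynam. Systems 32 (2012).

\bibitem[Po08]{Po08} S. Popa, \emph{On the superrigidity of malleable actions with spectral gap}, J. Amer. Math. Soc. 21 (2008).

\bibitem[Sa95]{Sa95} M. Sageev, \emph{Ends of group pairs and non-positively curved cube complexes}, Proc. London Math. Soc. 71 (1995).

\bibitem[Sh00]{Sh00} Y. Shalom, \emph{Rigidity of commensurators and irreducible lattices}, Invent. Math. 141 (2000).

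\bibitem[Shl26]{Shl26} D. Shlyakhtenko, \emph{On the II$_1$ factors of Fuchsian groups}, arXiv:2609.11074.

\bibitem[Zh26]{Zh26} S. Zhou, \emph{ICC property (T) groups without W$^*$-superrigidity}, arXiv:2608.02327.

\bibitem[\.Zu03]{Zu03} A. \.Zuk, \emph{Property (T) and Kazhdan constants for discrete groups}, Geom. Funct. Anal. 13 (2003).

\end{thebibliography}

\end{document}
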